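\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{algorithmic}
\usepackage{algorithm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ltwo}[1]{\|#1\|_{L^2}}

\title{Block Coordinate Descent: Complexity without Oracles\\ and the Limits of Preconditioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A block coordinate descent method reads one block of the data at a time and carries little information from one block to the next. We ask how fast any method of this kind can minimize a strongly convex quadratic. The block subproblems may be solved exactly or inexactly, with any preconditioner, or replaced by arbitrary computation. Only the bits passed between blocks are restricted. For condition number $\kappa$, accuracy $\epsilon$ and large dimension $N$ we prove two lower bounds. First, a method with $n$ blocks needs $\Omega(n\sqrt{\kappa}\log(1/\epsilon))$ block updates, unless the size of its messages is quadratic in the block size. Second, however many updates it makes, it must pass $\Omega(N\sqrt{\kappa}\log(1/\epsilon))$ bits. Both bounds are tight up to logarithms, and for two blocks we identify the optimal rate exactly. It follows that the pass count of conjugate gradients is optimal among all streaming algorithms with subquadratic memory, and that the known lower bound on rounds in distributed optimization holds without its structural assumption.

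\bigskip
\textbf{Keywords:} block coordinate descent, inexact methods, preconditioning, lower bounds, communication complexity, conjugate gradients.

\bigskip
\textbf{AMS:} 65F08; 65F10; 65Y20; 68Q11; 68Q17; 90C25
\end{abstract}

\section{Introduction}

Block coordinate descent is attractive for very large problems because an iteration touches one block of the data, and little has to be remembered between iterations. These two requirements leave the designer a great deal of freedom. Tappenden, Richt\'arik and Gondzio \cite{TRG} showed that the block subproblems can be solved inexactly, for instance by preconditioned conjugate gradients, at little cost in the number of updates. One can also add momentum \cite{Nesterov}, use variable metrics \cite{LeeWright}, choose blocks adaptively, compress the residual, or assemble a global preconditioner from sketches of the blocks. In this paper we determine how much all such devices can achieve in the worst case.

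\subsection{The Problem}

We consider the least squares problem
\begin{equation}\label{eq:f}
\min_{x\in\R^N}\ \{f(x):=\tfrac12\|Ax-b\|^2\},\qquad A=[A_1,\dots,A_n]\in\R^{N\times N},
\end{equation}
where $A$ is invertible and is divided into $n$ blocks of columns. Let $\mu$ be a strong convexity parameter of $f$ in the norm defined by the diagonal blocks $A_i^TA_i$ of the Hessian, and write $\mu=2/(\kappa+1)$. Suppressing logarithms, the method of \cite{TRG} needs $O(n\kappa)$ block updates, and accelerated coordinate descent \cite{Nesterov} needs $O(n\sqrt\kappa)$. In both methods an update passes on one vector of length $N$.

Can a block method do better? Some restriction is needed, because a method that passes on whole blocks can collect $A$ in $n$ updates and invert it. We restrict \emph{only the number of bits} that are passed on. A block may use its entries in any way, and its computation and storage are free.

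\subsection{Literature Review}

Lower bounds of order $\sqrt\kappa$ go back to Nemirovski and Yudin \cite{NY}. They have been extended to randomized matrix-vector algorithms \cite{BHSW,DEM}, to finite sums \cite{WS}, and to block methods whose iterates lie in a span of block gradients \cite{HFY}. These bounds concern algorithms that see the data through an oracle. An algorithm that reads the entries of $A$ can be faster than an oracle bound suggests. This happens, for example, when $A$ has a few outlying singular values \cite{DS}; see also the discussion in \cite{Simons}. The memory lower bounds of \cite{MSSV} also assume an oracle, and concern nonsmooth functions.

The work closest to our first result is that of Arjevani and Shamir \cite{AS}. They proved that distributed minimization of a sum of quadratics takes $\Omega(\sqrt\kappa\log(1/\epsilon))$ rounds, provided that the iterates are generated from local gradients and Hessians by a prescribed list of linear operations. Without this assumption they obtained a bound for a single round. The bounds for partitioned variables \cite{CLZ} and for networks \cite{Scaman} rest on assumptions of the same type.

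The work closest to our second result is that of Tsitsiklis and Luo \cite{TL}, who initiated the study of the number of bits needed to minimize a sum of two convex functions, and proved a bound of order $N\log(1/\epsilon)$. This was extended to many machines in \cite{KA}. Bounds quadratic in $N$ are known for linear systems when no limit is placed on the condition number \cite{VWW}. We know of no earlier lower bound on bits of order $N$ times a power of $\kappa$.

Our proofs borrow several ideas. Revealing one step of a hidden chain in each round is the pointer chasing argument of Nisan and Wigderson \cite{NW}, and chains of matrices over a finite field were studied in \cite{LLMR}. Random rotations are standard in oracle lower bounds \cite{BHSW,WS}. The conversion of information into a coupling is due to Marton \cite{Marton}, and we use it in the form given by Otto and Villani \cite{OV}. Restoring a uniform distribution after each portion of a protocol is in the spirit of lifting theorems \cite{GPW}, and the recursion in Lemma~\ref{lem:cone} resembles a Lieb--Robinson bound \cite{LR}.

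\subsection{Contribution}

Table~\ref{tab} compares our lower bounds with the performance of specific methods. In the table, $\ell=\sqrt\kappa\ln(1/\epsilon)$ and $\rho=(\sqrt\kappa-1)/(\sqrt\kappa+1)$.

\begin{table}[h!]\centering
{\small
\begin{tabular}{|l|l|c|c|c|}
\hline
Setting & Measure & Upper bound & Lower bound [this paper] & Result\\
\hline
two machines & error after $T$ rounds & $2\rho^T$ & $\rho^{T+1}/3$ & \ref{thm:rounds}, \ref{cor:dist}\\[1mm]
$n$ blocks & block updates & $O(n\sqrt\kappa\log(n\kappa/\epsilon))$ & $\Omega(n\ell)$ & \ref{thm:blocks}\\[1mm]
stream & passes & $O(\ell)$ & $\Omega(\ell)$ & \ref{cor:stream}\\[1mm]
two blocks & total bits & $O(N\sqrt\kappa\log\kappa\log(\kappa/\epsilon))$ & $\Omega(N\ell)$ & \ref{thm:bits}, \ref{thm:upper}\\[1mm]
\hline
\end{tabular}}
\caption{The first three upper bounds are those of the Chebyshev iteration, accelerated coordinate descent and conjugate gradients, in exact arithmetic. The fourth is proved in Section~\ref{sec:practical}.}
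\label{tab}
\end{table}

The bounds on updates and passes hold for every randomized algorithm whose messages, or memory, have at most $cm^2/\ell^4$ bits. Here $m$ is the block size, which must be at least $\ell^4/c$, and $c>0$ is an absolute constant. The bound on rounds holds under similar conditions. So for fixed $\kappa$ and $\epsilon$, a preconditioner that couples the blocks cannot beat acceleration until its construction moves a constant fraction of the data. The bound on bits places no restriction on the algorithm. It requires only that $N$ is at least a fixed polynomial in $\kappa$ and $1/\epsilon$.

The results have limits. They concern large blocks, and say nothing about updates of single coordinates. We do not determine the complexity when $\kappa$ is comparable to $N^2$, and for $\epsilon\le1/\kappa$ a factor $\log\kappa$ remains between the two bounds on bits.

\subsection{Outline}

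Section~\ref{sec:notation} introduces the notation and the hard instance. Section~\ref{sec:alg} defines the class of algorithms and proves the main technical estimate. The number of updates is bounded in Section~\ref{sec:updates}, and the number of bits in Section~\ref{sec:bits}. Section~\ref{sec:practical} gives a matching inexact method and the consequences for distributed and streaming computation.

\section{Assumptions and Notation}\label{sec:notation}

\subsection{Block structure and conditioning}

We write $x=(x^{(1)},\dots,x^{(n)})$ and $x^*=A^{-1}b$. Let $B$ be the block diagonal matrix with blocks $A_i^TA_i$, and let $\|x\|_B^2=x^TBx$. Throughout, $\kappa\ge9$ and
\[
\rho:=\frac{\sqrt\kappa-1}{\sqrt\kappa+1},\qquad
\mu:=\frac{2}{\kappa+1}=\frac{(1-\rho)^2}{1+\rho^2},\qquad
\tau:=\frac1{1-\rho},\qquad
\Gamma:=\frac1{\sqrt{1-\rho^2}}.
\]
We will use the elementary relations
\begin{equation}\label{eq:elem}
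\rho\ge\tfrac12,\qquad \tfrac12\sqrt\kappa\le\tau\le\sqrt\kappa,\qquad \tau\le2\Gamma^2,\qquad \ln(1/\rho)\le2/\tau.
\end{equation}
The class $\mathcal P_n(\kappa)$ consists of the problems \eqref{eq:f} with $A^TA\succeq\mu B$. A point $\hat x$ is an \emph{$\epsilon$-solution} if $\|\hat x-x^*\|_B\le\epsilon\|x^*\|_B$.

\subsection{The hard instance}

The block size $m$ is always assumed to exceed a sufficiently large absolute constant $m_0$. Let $Q_1,Q_2$ be independent Haar distributed matrices in $\SO(m)$, let $v_0\in\R^m$ be a fixed unit vector, and put
\begin{equation}\label{eq:hard}
A=\begin{bmatrix}I&-\rho Q_2\\-\rho Q_1&I\end{bmatrix},\qquad b=\begin{bmatrix}v_0\\0\end{bmatrix},\qquad N=2m.
\end{equation}
Column block $i$ depends on $Q_i$ only. We have $A=I-\rho U$ with $U$ orthogonal, so the singular values of $A$ lie in $[1-\rho,1+\rho]$. Also $B=(1+\rho^2)I$. Hence the problem belongs to $\mathcal P_2(\kappa)$, and relative errors in $\|\cdot\|_B$ and in the Euclidean norm agree. The block subproblems are trivial, and the whole difficulty lies in the coupling.

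Let $[j]=1$ for odd $j$ and $[j]=2$ for even $j$. The \emph{orbit} of $v_0$ is the sequence
\[
v_j:=Q_{[j]}v_{j-1},\qquad j\ge1.
\]
Let $\iota_jv=(v,0)$ for even $j$ and $\iota_jv=(0,v)$ for odd $j$. The Neumann series gives
\begin{equation}\label{eq:series}
x^*=\sum_{j\ge0}\rho^j\iota_jv_j.
\end{equation}
Note that $v_j$ is produced by the matrix of one block and contributes to the variables of the other.

\subsection{Distance from uniformity}

For a random vector or matrix $\xi$ we write $\Ltwo{\xi}=(\E\|\xi\|^2)^{1/2}$, using the Frobenius norm for matrices. A random element of the unit sphere of $\R^m$, or of $\SO(m)$, is \emph{uniform given $H$} if its conditional law is the invariant probability measure. For such an element $\xi$, let $\delta(\xi\mid H)$ be the Wasserstein distance $W_2$ between its conditional law and the invariant measure, with respect to the Euclidean or Frobenius distance, and let
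\[
d(\xi\mid H):=\Ltwo{\delta(\xi\mid H)}.
\]
Thus $d(\xi\mid H)$ is the least value of $\Ltwo{\xi-\xi'}$ over all $\xi'$ that are uniform given $H$, possibly on an enlarged probability space. All maps are assumed to be Borel, and optimal couplings are chosen measurably \cite[Corollary 5.22]{Villani}.

The one substantial result that we import is the following transport inequality: for every probability measure $\nu$ on $\SO(m)$,
\begin{equation}\label{eq:T2}
W_2(\nu,\mathrm{Haar})^2\le\frac{8}{m-2}\,\mathrm{KL}(\nu\,\|\,\mathrm{Haar}).
\end{equation}
Indeed, $\SO(m)$ with the Riemannian metric induced by the Frobenius norm has Ricci curvature $(m-2)/4$ \cite[Appendix F]{AGZ}. On a compact connected manifold with Ricci curvature at least $k>0$, one has $W_2^2\le(2/k)\,\mathrm{KL}$ relative to the normalized volume \cite{OV}. Finally, the geodesic distance dominates the Frobenius distance.

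\section{The Algorithms}\label{sec:alg}

Our lower bounds apply to every method of the following form.

\begin{algorithm}[H]
\caption{A general block method}\label{alg}
\begin{algorithmic}[1]
\STATE Input: $b$, $\kappa$ and a random string, which are public. Only block $i$ knows $A_i$.
\STATE Start with an empty public board.
\FOR{$k=1,\dots,K$}
\STATE Choose a block $i$, as any function of the public information.
\STATE Block $i$ appends $S$ bits to the board, as any function of $A_i$ and the public information.
\ENDFOR
\STATE Each block $i$ outputs $\hat x^{(i)}$, as any function of $A_i$ and the public information.
\end{algorithmic}
\end{algorithm}

\subsection{Generic description}

We call one pass through the loop an \emph{update}. The board is never erased, so a block can reproduce anything it has computed before. In effect it has unlimited private storage, for example for a Cholesky factor. In the method of \cite{TRG}, the active block posts the change in the residual. An algorithm that reads one block at a time and keeps $S$ bits of memory between reads is also covered, since it can post its entire memory.

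When $n=2$ we call the blocks \emph{players}, and use two variants of the model.
\begin{itemize}
\item A \emph{$(T,C)$-protocol} has $T$ rounds. In each round both players post a message, simultaneously, which may depend on the earlier rounds. For each value of the initial public information, the whole transcript takes at most $2^C$ values. Algorithm~\ref{alg} is a $(K,KS)$-protocol in which one player is silent in each round.
\item A \emph{$C$-bit protocol} is Algorithm~\ref{alg} with $S=1$ and $K=C$. This is the usual model of randomized communication complexity.
\end{itemize}

\subsection{Histories}

In the analysis we let the players reveal additional information and draw auxiliary random variables. Let $X_1,X_2$ be their private data. A \emph{history} is a random variable $H$ given which $X_1$ and $X_2$ are independent. A variable is \emph{held} by player $i$ if it is a function of $(X_i,H)$. Two operations preserve conditional independence.
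\begin{enumerate}
\item \emph{Announcing.} A player reveals a variable $Z$ that it holds, and $H$ becomes $(H,Z)$. This does not change the conditional law of the other player's data.
\item \emph{Sampling.} A player adds to its data a variable drawn, with fresh randomness, from a law that depends on its data and on $H$. In particular, the holder of $\xi$ can sample $\xi'$, uniform given $H$, that is optimally coupled with $\xi$ given $H$.
\end{enumerate}
The messages of a protocol are announcements. They remain so, and their values do not change, when further information is announced or sampled.

\begin{definition}
A \emph{fresh position} consists of a history $H$, a unit vector $v_0$ determined by $H$, and matrices $Q_1,Q_2\in\SO(m)$ that are held by players 1 and 2 respectively and are uniform given $H$. Its orbit $(v_j)$ and its solution $x^*$ are defined as in \eqref{eq:series}.
\end{definition}

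The hard instance is a fresh position, with $H$ equal to the random string. In a fresh position, $v_j$ is held by player $[j]$ once $v_{j-1}$ has been announced. So $v_1,v_2,\dots$ can be announced in turn.

\begin{lemma}\label{lem:prod}
Let $H$ be a history. Suppose that one player holds a unit vector $v\in\R^m$, and the other holds $Q\in\SO(m)$ and a matrix $\Delta$ with $m$ columns.
\begin{enumerate}
\item[(i)] $\E[\|\Delta v\|^2\mid H]^{1/2}\le\E[\|\Delta\|_F^2\mid H]^{1/2}\,\big(\delta(v\mid H)+m^{-1/2}\big)$.
\item[(ii)] If $\Delta$ has operator norm at most $2$, then $\Ltwo{\Delta v}\le2\,d(v\mid H)+m^{-1/2}\Ltwo{\Delta}$.
\item[(iii)] If $H'$ is obtained from $H$ by announcements of the holder of $v$, then
\[
d(Qv\mid H')\le d(v\mid H)+m^{-1/2}\,d(Q\mid H).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let the holder of $v$ sample an optimally coupled $u$ that is uniform given $H$. Given $H$, the pair $(v,u)$ is independent of $\Delta$. Hence $\E[\|\Delta u\|^2\mid H]=\E[\|\Delta\|_F^2\mid H]/m$, and both (i) and (ii) follow from $\Delta v=\Delta(v-u)+\Delta u$.

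For (iii), let the other player sample an optimally coupled $Q'$ that is uniform given $H$. The vector $Q'u$ is uniform given $H$ and all the data of the holder of $v$. In particular it is uniform given $H'$. It remains to take norms in $Qv-Q'u=Q(v-u)+(Q-Q')u$.
\end{proof}

The next two lemmas show that a matrix stays close to a uniform one when little has been said about it.

\begin{lemma}\label{lem:msg}
Let a player hold a matrix $Q$ that is uniform given the history $H$. Let $Z$ be a sequence of announcements that takes at most $2^C$ values for each value of $H$, and put $\lambda=\ln(1/\Prob(Z\mid H))$. Then this player can sample $Q'$, uniform given $(H,Z)$, such that
\[
\E[\|Q-Q'\|_F^2\mid H,Z]\le\frac{8\lambda}{m-2}.
\]
Moreover, $\Ltwo{Q-Q'}\le\sqrt{8C/m}$ and $\Prob(\lambda>C)\le(2/e)^C$.
\end{lemma}
\begin{proof}
The law of $Q$ given $(H,Z)$ has density at most $e^\lambda$ with respect to Haar measure, so \eqref{eq:T2} gives the first claim. The second follows from $\E\lambda\le C\ln2$ and $m\ln 2\le m-2$. For the third, sum over the at most $2^C$ values of $Z$ that have conditional probability below $e^{-C}$.
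\end{proof}

\begin{lemma}\label{lem:reveal}
In a fresh position, let $G=(H,v_1,\dots,v_j)$. Let $Z$ be a sequence of further announcements that takes at most $2^C$ values for each value of $G$. Then, for $i=1,2$,
\[
d(Q_i\mid G)\le\sqrt{8j},\qquad d(Q_i\mid G,Z)\le\sqrt{8j}+\sqrt{8C/m}.
\]
\end{lemma}
\begin{proof}
If $j\ge m/2$, the first bound holds because any two rotations are at distance at most $2\sqrt m$. Let $j<m/2$. Each announcement reveals the value of one matrix at a vector that is already known. By induction, the law of $Q_i$ given $G$ is the invariant measure on a coset $\{Q\in\SO(m):QE=F\}$, where $E$ and $F$ are determined by $G$ and have $r\le j$ orthonormal columns.

Draw an independent, uniformly distributed orthonormal $r$-frame $F'$. There is a product $R$ of $r$ plane rotations, depending only on $F$ and $F'$, with $RF=F'$: move the columns one at a time, working in the orthogonal complement of those already placed. The matrix $I-R$ has rank at most $2r$ and operator norm at most $2$, so $\|Q_i-RQ_i\|_F^2\le8j$. Given $G$ and $F'$, the matrix $RQ_i$ has the invariant law on $\{Q:QE=F'\}$. It is therefore uniform given $G$, which proves the first bound.

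For the second bound, let player $i$ sample $Q'$, uniform given $G$, with $\Ltwo{Q_i-Q'}\le\sqrt{8j}$. Then announce $Z$, apply Lemma~\ref{lem:msg} to $Q'$, and use the triangle inequality.
\end{proof}

\subsection{Technical result}

We first show that a round of communication uncovers at most one vector of the orbit.

\begin{lemma}\label{lem:round}
Run a $(T,C)$-protocol from a fresh position. Let $H_j$ consist of $H$, the vectors $v_1,\dots,v_j$, and the messages of the first $\min\{j,T\}$ rounds. Then $H_j$ is a history and, for all $j\ge1$,
\[
d(v_j\mid H_{j-1})\le(j-1)\big(\sqrt{8j/m}+\sqrt{8C}/m\big).
\]
\end{lemma}
\begin{proof}
For $j=1$ the distance is zero. Let $j\ge1$, and regard the messages after round $T$ as empty. Given $H_{j-1}$, player $[j]$ holds $v_j$ and the other player holds $Q_{[j+1]}$. Let $G$ be $H_{j-1}$ together with the message of that other player in round $j$. This announcement does not affect the conditional law of $v_j$, so $d(v_j\mid G)=d(v_j\mid H_{j-1})$.

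The history $G$ can also be reached by announcing $v_1,\dots,v_{j-1}$ first and the messages afterwards. Lemma~\ref{lem:reveal} therefore gives $d(Q_{[j+1]}\mid G)\le\sqrt{8j}+\sqrt{8C/m}$. Finally, $H_j$ is obtained from $G$ by announcements of player $[j]$. By Lemma~\ref{lem:prod}(iii),
\[
d(v_{j+1}\mid H_j)\le d(v_j\mid H_{j-1})+\sqrt{8j/m}+\sqrt{8C}/m,
\]
and the claim follows by induction.
\end{proof}

The following estimate is used in all of our lower bounds.

\begin{theorem}\label{thm:tech}
Run a $(T,C)$-protocol from a fresh position, and let $\hat x^{(i)}$ be held by player $i$ at its end. Put
\[
L:=T+1+\tau,\qquad\gamma:=9\Big(\sqrt{L^4/m}+\sqrt{L^3C/m^2}\Big),
\]
and assume that $\gamma\le1/2$. Then
\begin{enumerate}
\item[(i)] $\E\,\big|\|x^*\|^2-\Gamma^2\big|\le4\gamma\Gamma^2$;
\item[(ii)] $\Prob\big(\|\hat x-x^*\|<\tfrac12\rho^{T+1}\Gamma\big)\le6\gamma$.
\end{enumerate}
\end{theorem}
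\begin{proof}
Let $\alpha_j=3j(\sqrt{j/m}+\sqrt C/m)$. By Lemma~\ref{lem:round},
\begin{equation}\label{eq:alpha}
d(v_j\mid H_{j-1})+m^{-1/2}\le\alpha_j,\qquad j\ge1.
\end{equation}
Fix $s\in\{0,T+1\}$ and put $R=\rho^s\Gamma$. Let $J$ be a random integer with $\Prob(J=s+k)=(1-\rho)\rho^k$ for $k\ge0$. Then $\E J\le L$ and $\E J^2\le2L^2$, so $\E J^{3/2}\le2L^{3/2}$. Since $\tau\le\sqrt{2L}\,\Gamma$ by \eqref{eq:elem},
\begin{equation}\label{eq:sumalpha}
\sum_{j\ge s}\rho^j\alpha_j=\rho^s\tau\,\E\alpha_J\le3\rho^s\tau\Big(\frac{2L^{3/2}}{\sqrt m}+\frac{L\sqrt C}{m}\Big)\le\gamma R.
\end{equation}

Consider the partial sums $y_k=\sum_{s\le j<k}\rho^j\iota_jv_j$, and let $Y=\sup_k\Ltwo{y_k}$, which is finite. We have
\[
\|y_k\|^2=\sum_{s\le j<k}\rho^{2j}+2\sum_{s<j<k}\rho^j\langle\iota_jv_j,y_j\rangle.
\]
The vector $y_j$ is determined by $H_{j-1}$. Lemma~\ref{lem:prod}(i), the Cauchy--Schwarz inequality and \eqref{eq:alpha} give $\E|\langle\iota_jv_j,y_j\rangle|\le\alpha_jY$. By \eqref{eq:sumalpha}, $Y^2\le R^2+2\gamma RY$, and hence $Y\le2R$. Letting $k\to\infty$, we obtain
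\begin{equation}\label{eq:tailnorm}
\E\,\big|\|y_\infty\|^2-R^2\big|\le2\gamma RY\le4\gamma R^2.
\end{equation}
For $s=0$ this is (i).

Now take $s=T+1$, and let $w=\hat x-\sum_{j\le T}\rho^j\iota_jv_j$, so that $\hat x-x^*=w-y_\infty$. Given $H_T$, player $i$ holds $w^{(i)}$, and hence a unit vector $\bar w^{(i)}$ of which $w^{(i)}$ is a multiple. Projecting in each block, we get
\[
\|\hat x-x^*\|^2\ge\|y_\infty\|^2-V^2,\qquad V:=\sum_{i=1}^2|\langle y_\infty^{(i)},\bar w^{(i)}\rangle|\le\sum_{j>T}\rho^j|\langle v_j,\bar w^{([j+1])}\rangle|.
\]
For $j>T$, given $H_{j-1}$, the vectors $v_j$ and $\bar w^{([j+1])}$ are held by different players. Lemma~\ref{lem:prod}(i), with \eqref{eq:alpha} and \eqref{eq:sumalpha}, gives $\Ltwo{V}\le\gamma R$. Together with \eqref{eq:tailnorm}, this shows that
\[
\E\,\big(R^2-\|\hat x-x^*\|^2\big)_+\le(4\gamma+\gamma^2)R^2\le\tfrac92\gamma R^2.
\]
Markov's inequality at the level $\frac34R^2$ proves (ii).
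\end{proof}

\section{Complexity Analysis: Number of Updates}\label{sec:updates}

In this section $c>0$ is a sufficiently small absolute constant. Probabilities refer to both the instance and the algorithm. By averaging, each bound also holds for some fixed instance.

\subsection{Two blocks}

\begin{theorem}\label{thm:rounds}
Let $L=T+1+\tau$, and suppose that $L^4\le cm$ and $L^3C\le cm^2$. On the instance \eqref{eq:hard}, the output of any $(T,C)$-protocol satisfies
\[
\|\hat x-x^*\|>\tfrac13\rho^{T+1}\|x^*\|
\]
with probability at least $9/10$.
\end{theorem}
\begin{proof}
In Theorem~\ref{thm:tech} we have $\gamma\le18\sqrt c$. Except with probability $10\gamma$, both $\|x^*\|\le\sqrt2\,\Gamma$ and $\|\hat x-x^*\|\ge\frac12\rho^{T+1}\Gamma$ hold. It remains to note that $2\sqrt2<3$.
\end{proof}

\subsection{Many blocks}

For even $n$, take the direct sum of $n/2$ independent copies of \eqref{eq:hard}. This is a problem in $\mathcal P_n(\kappa)$ with $N=nm$.

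\begin{theorem}\label{thm:blocks}
Let $n$ be even, and consider Algorithm~\ref{alg} on this problem.
\begin{enumerate}
\item[(i)] Let $T\ge1$ be an integer and $L=T+1+\tau$. Suppose that $L^4\le cm$ and $S\le cm^2/L^4$. If $K\le nT/4$, then $\|\hat x-x^*\|_B>\frac16\rho^{T+1}\|x^*\|_B$ with probability at least $9/10$.
\item[(ii)] Let $\epsilon\le1/144$ and $\ell=\sqrt\kappa\ln(1/\epsilon)$. Suppose that $\ell^4\le cm$ and $S\le cm^2/\ell^4$. If the output is an $\epsilon$-solution with probability greater than $1/10$, then
\[
K>\tfrac1{48}\,n\sqrt\kappa\,\ln(1/\epsilon).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Fix one copy, and make the matrices of all other copies public. The two blocks of the chosen copy can then simulate the algorithm. An update of any other block needs no communication, and an update of one of their own blocks takes one round. Stop the simulation just before a $(T+1)$st round would be needed, and output zero in that case. This is a $(T,TS)$-protocol from a fresh position, with $\gamma\le18\sqrt c$. Call the copy \emph{bad} if the simulated output has error less than $\frac12\rho^{T+1}\Gamma$. By Theorem~\ref{thm:tech}(ii), this has probability at most $6\gamma$.

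By Markov's inequality, at most a quarter of the copies are bad, except with probability $24\gamma$. Since $K\le nT/4$, at least half of the $n/2$ copies receive at most $T$ updates. For these, the simulated and actual outputs agree. Thus at least $n/8$ copies have error at least $\frac12\rho^{T+1}\Gamma$, and
\[
\|\hat x-x^*\|^2\ge\tfrac n{32}\rho^{2T+2}\Gamma^2.
\]
Summing Theorem~\ref{thm:tech}(i) over the copies shows that $\|x^*\|^2\le n\Gamma^2$, except with probability $4\gamma$. As $\sqrt{32}<6$, the claim follows.

(ii) Take $T=\lfloor\frac\tau4\ln(1/\epsilon)\rfloor$. By \eqref{eq:elem},
\begin{equation}\label{eq:Teps}
T\ge\ell/12,\qquad L\le\ell,\qquad\rho^{T+1}\ge\tfrac12\sqrt\epsilon\ge6\epsilon.
\end{equation}
Part (i) now forces $K>nT/4\ge n\ell/48$.
\end{proof}

We make three comments on these results.
\begin{enumerate}
\item \emph{Preconditioning.} A preconditioner for a single block is free in our model. One that couples several blocks must be built and applied through the board. Theorem~\ref{thm:blocks} covers both kinds, including the updates spent on their construction.
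\item \emph{Function values.} Since $f(x)\ge\frac\mu2\|x-x^*\|_B^2$, the bounds carry over to the objective. In particular, choose $T=\lceil4K/n\rceil$ and $\tau=T+2$ in part (i). Then $\rho^{T+1}\ge1/e$ and $\mu\ge1/(2\tau^2)$, so
\[
f(\hat x)-f^*=\Omega\big(n^2\|x^*\|_B^2/(K+n)^2\big).
\]
This matches the order of the accelerated rate for convex problems \cite{Nesterov}.
\item \emph{Finite precision.} The blocks may round their matrices before they start. Rounding to $O(\log(N\kappa/\epsilon))$ bits per entry changes $x^*$ by a relative amount below $\epsilon$, and the strong convexity parameter by at most a constant factor. The bounds in terms of $\epsilon$ therefore hold for such inputs too, with different constants.
\end{enumerate}

\section{Complexity Analysis: Number of Bits}\label{sec:bits}

Theorem~\ref{thm:rounds} leaves open the possibility that many short messages are cheaper in total than a few long ones. We now rule this out. The argument has to use the order in which the bits are written, because a proposed solution can be \emph{checked} by exchanging a constant number of vectors.

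Throughout this section $h=\lfloor m/600\rfloor$. A \emph{phase} is a run of $h$ consecutive bits of the protocol, which may be written by the two players in any order.

\subsection{A bounded number of phases}

The first lemma says that $g$ phases reveal almost nothing about the $g$th step of the orbit.

\begin{lemma}\label{lem:cone}
Let $g\ge1$ and $m\ge m_02^{5g}$. Let $Z$ be the transcript of a $gh$-bit protocol run from a fresh position. Then
\[
d(v_g\mid H,v_1,\dots,v_{g-1},Z)\le5\cdot2^{-g}.
\]
\end{lemma}
\begin{proof}
Let $Z_p$ be the transcript of the first $p$ phases. Put $G_j=(H,v_1,\dots,v_{j-1})$ and
\[
\beta_j^p:=d(v_j\mid G_j,Z_p),\qquad 1\le j\le g,\quad 0\le p\le g.
\]
Fix $j<g$ and write $Q=Q_{[j+1]}$. Start from the history $G_j$, at which $v_j$ and $Q$ are held by different players. The holder of $Q$ samples $Q^0$, uniform given $G_j$, as in Lemma~\ref{lem:reveal}. The protocol is then run. After phase $q$, the same player applies Lemma~\ref{lem:msg} to $Q^{q-1}$ and obtains $Q^q$, uniform given $(G_j,Z_q)$.

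The vector $Q^pv_j$ is uniform given $(G_j,Z_p,v_j)$. Since $v_{j+1}=Qv_j$,
\begin{equation}\label{eq:telescope}
\beta_{j+1}^p\le\Ltwo{(Q-Q^0)v_j}+\sum_{q=1}^p\Ltwo{(Q^{q-1}-Q^q)v_j}.
\end{equation}
Lemma~\ref{lem:round} with no communication gives $\beta_j^0\le(j-1)\sqrt{8j/m}$. By Lemma~\ref{lem:prod}(ii), the first term of \eqref{eq:telescope} is therefore at most $2\beta_j^0+\sqrt{8j/m}\le6j^{3/2}/\sqrt m$.

For the term with index $q$, condition on $(G_j,Z_q)$. By Lemma~\ref{lem:msg}, outside an event of probability $(2/e)^h$ that is determined by this history,
\[
\E[\|Q^{q-1}-Q^q\|_F^2\mid G_j,Z_q]\le\frac{8h}{m-2}\le\frac1{64}.
\]
Outside that event we use Lemma~\ref{lem:prod}(i), and on it we use the bound $2$. For $m\ge m_0$ this gives
\[
\Ltwo{(Q^{q-1}-Q^q)v_j}\le\tfrac18\big(\beta_j^q+m^{-1/2}\big)+2(2/e)^{h/2}\le\tfrac18\beta_j^q+m^{-1/2}.
\]
We have $g^3\le4\cdot2^g$, so $7g^{3/2}/\sqrt m\le4^{-g}$. Substituting into \eqref{eq:telescope}, we obtain
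\[
\beta_{j+1}^p\le4^{-g}+\tfrac18\sum_{q=1}^p\beta_j^q.
\]
Let $\phi_j=\max_{1\le p\le g}2^{-p}\beta_j^p$. Then $\phi_1\le1$ and $\phi_{j+1}\le\frac12 4^{-g}+\frac14\phi_j$. Hence $\phi_g\le4^{1-g}+4^{-g}$, and $\beta_g^g\le2^g\phi_g\le5\cdot2^{-g}$.
\end{proof}

On its own, Lemma~\ref{lem:cone} handles only $O(\log m)$ phases. To continue, we replace the matrices by new, exactly uniform ones that generate almost the same orbit. Since the matrices are orthogonal, the errors made in successive replacements merely add up.

\begin{lemma}\label{lem:renew}
Under the assumptions of Lemma~\ref{lem:cone}, let $g$ be even and put $H'=(H,v_1,\dots,v_g,Z)$. The players can sample $Q_1',Q_2'$ that form a fresh position with history $H'$ and initial vector $v_0'=v_g$, and whose orbit satisfies
\[
\Ltwo{v_{g+r}-v_r'}\le10\cdot2^{-g}+9(g+r)^{5/2}m^{-1/2},\qquad r\ge1.
\]
\end{lemma}
\begin{proof}
Let $G=(H,v_1,\dots,v_{g-1},Z)$. Given $G$, player 2 holds $v_g$. Player 1 samples an optimally coupled $Q_1'$ that is uniform given $G$. Player 2 then announces $v_g$, and samples an optimally coupled $Q_2'$ that is uniform given $H'$. The announcement does not change the law of $Q_1'$, so the new position is fresh. By Lemma~\ref{lem:reveal}, the differences $\Delta_i=Q_i-Q_i'$ satisfy
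\[
\Ltwo{\Delta_i}\le\sqrt{8g}+\sqrt{8gh/m}\le3\sqrt g.
\]
Since $v_{g+k+1}-v_{k+1}'=Q_{[k+1]}(v_{g+k}-v_k')+\Delta_{[k+1]}v_k'$, we have
\[
\Ltwo{v_{g+r}-v_r'}\le\sum_{k=0}^{r-1}\Ltwo{\Delta_{[k+1]}v_k'}.
\]
We bound each term by Lemma~\ref{lem:prod}(ii). For $k=0$ we use the history $G$ and Lemma~\ref{lem:cone}, which gives $10\cdot2^{-g}+3\sqrt{g/m}$. For $k\ge1$ we use the history $(H',v_1',\dots,v_{k-1}')$, given which $v_k'$ and $\Delta_{[k+1]}$ are held by different players. Lemma~\ref{lem:round}, applied to the new position with no communication, gives the bound $(6k^{3/2}+3\sqrt g)/\sqrt m$. The sum is at most $10\cdot2^{-g}+(6r^{5/2}+3r\sqrt g)/\sqrt m$.
\end{proof}

\subsection{Arbitrary protocols}

We can now prove the main result of this section.

\begin{theorem}\label{thm:bits}
There are absolute constants $\kappa_0$ and $c_0$ for which the following holds. Let $\kappa\ge\kappa_0$, $\epsilon\le1/16$ and $m\ge c_0\kappa^4\epsilon^{-5}$. If a $C$-bit protocol returns an $\epsilon$-solution of \eqref{eq:hard} with probability greater than $1/10$, then
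\[
C\ge\frac{N\sqrt\kappa\,\ln(1/\epsilon)}{20000}.
\]
\end{theorem}
\begin{proof}
Let $g$ be the least even integer with $2^g\ge600\tau^{3/2}/\epsilon$. Then $2^g\le2400\tau^{3/2}/\epsilon$, so $m\ge m_02^{5g}$ if $c_0$ is large. Put $k=\lceil C/(gh)\rceil$ and $T=kg$, and pad the protocol to $kgh$ bits. Apply Lemma~\ref{lem:renew} $k$ times, each time to the current fresh position and the next $gh$ bits. This is permitted because the players keep their original matrices, so the remaining bits of the protocol are still announcements.

We follow the effect on the orbit. Start with $u_j=v_j$ for all $j$. At the $s$th application, keep $u_j$ for $j\le sg$, and replace $u_{sg+r}$, for $r\ge1$, by the $r$th vector of the new orbit. At the end, $u_0,\dots,u_T$ are determined by the history, and $(u_{T+r})_{r\ge0}$ is the orbit of the last position. The vector $u_j$ is changed at most $j$ times, each time by at most $10\cdot2^{-g}+9j^{5/2}/\sqrt m$ in $L^2$. Let $\tilde x=\sum_j\rho^j\iota_ju_j$.

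We have $\sum_j j\rho^j\le\tau^2$ and $\sum_jj^4\rho^j\le24\tau^5$. By H\"older's inequality, $\sum_jj^{7/2}\rho^j\le24\tau^{9/2}$. Using \eqref{eq:elem}, we obtain for large $c_0$
\begin{equation}\label{eq:close}
\Ltwo{x^*-\tilde x}\le10\tau^22^{-g}+216\tau^{9/2}m^{-1/2}\le\epsilon\Gamma/20.
\end{equation}

Since $T$ is even, $\tilde x=y+\rho^Tx'$, where $y=\sum_{j<T}\rho^j\iota_ju_j$ is determined by the last history and $x'$ is the solution of the last position. That history contains the whole transcript, so player $i$ holds block $i$ of $\rho^{-T}(\hat x-y)$. Apply Theorem~\ref{thm:tech}(ii) to this vector and the last position, with no rounds and no bits. Apply Theorem~\ref{thm:tech}(i) to the original position, again with no communication. In both cases $\gamma=9(1+\tau)^2/\sqrt m$. Together with \eqref{eq:close}, this shows that
\[
\|\hat x-\tilde x\|\ge\tfrac12\rho^{T+1}\Gamma,\qquad\|x^*\|\le\sqrt2\,\Gamma,\qquad\|x^*-\tilde x\|\le\tfrac12\epsilon\Gamma
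\]
all hold, except with probability $10\gamma+1/100\le1/10$.

If $\rho^{T+1}\ge4\epsilon$, these inequalities imply $\|\hat x-x^*\|\ge\frac32\epsilon\Gamma>\epsilon\|x^*\|$, contrary to our assumption. Therefore
\[
\frac Ch+g+1\ge T+1>\frac{\ln(1/(4\epsilon))}{\ln(1/\rho)}\ge\frac\tau4\ln(1/\epsilon).
\]
If $\kappa_0$ is large, then $g+1\le\log_2(4800\tau^{3/2}/\epsilon)\le\frac\tau8\ln(1/\epsilon)$. So $C\ge\frac18h\tau\ln(1/\epsilon)$, and the result follows from $h\ge N/1250$ and $\tau\ge\sqrt\kappa/2$.
\end{proof}

The same bound holds for $KS$ in Algorithm~\ref{alg} with any $n\ge2$. Indeed, subdividing the two column blocks of \eqref{eq:hard} does not change $B$, and two players can simulate the smaller blocks.

\section{Practical aspects of the lower bounds}\label{sec:practical}

\subsection{A matching inexact method}

For two blocks, the bounds are nearly attained by Young's overrelaxation \cite{Young} with inexact residuals. We encode each message relative to an earlier one, as in \cite{TL,LKH}.

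\begin{theorem}\label{thm:upper}
Let $r\in(\rho,1)$ and $\theta=r/(r-\rho)$. There is a deterministic method of the form of Algorithm~\ref{alg}, with $S=O(N\log(\theta\kappa))$, that satisfies
\[
\|\hat x-x^*\|_B\le10\,\theta^2r^{K-1}\|x^*\|_B
\]
on every problem in $\mathcal P_2(\kappa)$. In particular, an $\epsilon$-solution can be found with a total of $O(N\sqrt\kappa\log\kappa\log(\kappa/\epsilon))$ bits.
\end{theorem}
\begin{proof}
After a private change of variables in each block, we may assume that $B=I$. Then $A^TA=I+D$, where $D$ has zero diagonal blocks. The spectrum of $D$ is symmetric about zero, so $\|D\|\le1-\mu=2\rho/(1+\rho^2)$. Also $\|b\|/\sqrt2\le\|x^*\|\le\sqrt\kappa\,\|b\|$.

Start from $x=0$ and $y_{-1}=y_0=0$. At update $k$, block $i=[k]$ sets
\[
x^{(i)}\leftarrow x^{(i)}-(1+\rho^2)A_i^T\big(A_ix^{(i)}+y_{k-1}-b\big),
\]
and posts a vector $y_k$ with $\|y_k-A_ix^{(i)}\|\le r^{k+1}\|b\|$. Let $e_k\in\R^N$ be the error in block $[k]$ after update $k$, padded with zeros, and let $e_{-1},e_0$ be the initial errors of the two blocks. With $X=-(1+\rho^2)D/(2\rho)$ we have
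\[
e_k=2\rho Xe_{k-1}-\rho^2e_{k-2}+\eta_k,\qquad\|\eta_k\|\le2r^k\|b\|.
\]
Let $p_k$ be the Chebyshev polynomials of the second kind. Then
\[
e_k=\rho^kp_k(X)e_0-\rho^{k+1}p_{k-1}(X)e_{-1}+\sum_{j=1}^k\rho^{k-j}p_{k-j}(X)\eta_j.
\]
The matrix $X$ is symmetric with $\|X\|\le1$, so $\|p_k(X)\|\le k+1$. Hence
\[
\|e_k\|\le r^k\big(2\theta\|x^*\|+2\theta^2\|b\|\big)\le5\theta^2r^k\|x^*\|,
\]
and this final bound also holds for $k=-1,0$. It gives the stated error.

It remains to count bits. The vector to be encoded at update $k$ lies within distance
\[
\|e_k\|+\|e_{k-2}\|+r^{k-1}\|b\|\le88\,\theta^2\sqrt\kappa\;r^{k+1}\|b\|
\]
of the public vector $y_{k-2}$. A ball of radius $R$ in $\R^N$ has a $\zeta$-net with at most $(1+2R/\zeta)^N$ points, so $O(N\log(\theta\kappa))$ bits suffice. For the last claim take $r=(1+\rho)/2$, for which $\theta=\sqrt\kappa$ and $K=O(\sqrt\kappa\log(\kappa/\epsilon))$.
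\end{proof}

Theorems~\ref{thm:rounds} and~\ref{thm:upper} show that, in high dimension, $\rho$ is exactly the best rate per update that a two-block method with subquadratic messages can guarantee.

\subsection{Distributed optimization}

Suppose that two machines hold functions $f_1$ and $f_2$, and that the transcript must determine an approximate minimizer of $f_1+f_2$. (If only one machine knows the answer, posting it costs one more round and $O(N\log(1/\epsilon))$ bits.)

\begin{corollary}\label{cor:dist}
Theorems~\ref{thm:rounds} and~\ref{thm:bits} hold for this problem, with $f_1$ and $f_2$ quadratics whose Hessians have all their eigenvalues in $[1,\kappa]$.
\end{corollary}
\begin{proof}
For the instance \eqref{eq:hard}, expanding the squares shows that $f=f_1+f_2$, where
\begin{align*}
f_1(x)&=\tfrac\rho2\|x^{(2)}-Q_1x^{(1)}\|^2+\tfrac{(1-\rho)^2}4\|x\|^2,\\
f_2(x)&=\tfrac\rho2\|x^{(1)}-Q_2x^{(2)}\|^2+\tfrac{(1-\rho)^2}4\|x\|^2-\langle v_0,x^{(1)}-\rho Q_2x^{(2)}\rangle+\tfrac12.
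\end{align*}
The function $f_i$ depends only on $Q_i$. Its Hessian has eigenvalues $(1-\rho)^2/2$ and $(1+\rho)^2/2$, whose ratio is $\kappa$. Rescaling both functions completes the proof.
\end{proof}

This is the round bound of \cite{AS} without the structural assumption. It also shows that the bit complexity of the problem of \cite{TL} grows at least like $\sqrt\kappa$.

\subsection{Streaming solvers}

A streaming algorithm reads a matrix row by row in each pass, and has $S$ bits of memory. Its output is a function of the final state of the memory. It may use unlimited time and randomness.

\begin{corollary}\label{cor:stream}
Let $\epsilon\le1/144$ and $\ell=\sqrt\kappa\ln(1/\epsilon)$, and suppose that $\ell^4\le cm$ and $S\le cm^2/\ell^4$. Consider a streaming algorithm that solves every symmetric positive definite system of order $4m$ and condition number at most $4\kappa$ to relative Euclidean error $\epsilon$, with probability greater than $1/10$. Then it makes more than $\ell/24$ passes.
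\end{corollary}
\begin{proof}
Define an orthogonal map on $(\R^m)^4$ by $\tilde U(y_1,y_2,y_3,y_4)=(y_4,Q_1y_1,y_2,Q_2y_3)$. Let $\tilde A=I-\sqrt\rho\,\tilde U$ and $\tilde b=(v_0,0,0,0)$, and consider the system $\tilde A^T\tilde Ay=\tilde A^T\tilde b$. Its right hand side is $(v_0,0,0,-\sqrt\rho\,v_0)$, which is public. Its matrix is $(1+\rho)I-\sqrt\rho(\tilde U+\tilde U^T)$, with condition number at most
\[
\frac{(1+\sqrt\rho)^4}{(1-\rho)^2}\le4\kappa.
\]
The first $2m$ rows depend only on $Q_1$, and the last $2m$ rows only on $Q_2$. Substitution shows that the solution satisfies $(y_1,y_3)=x^*$ and $\|y\|^2=(1+\rho)\|x^*\|^2$.

The players simulate $P$ passes in $2P$ rounds by posting the memory. Let $T$ be as in \eqref{eq:Teps}. If $2P\le T$, Theorem~\ref{thm:rounds} shows that, with probability at least $9/10$, the relative error exceeds $\rho^{T+1}/(3\sqrt2)>\epsilon$. Hence $P>T/2\ge\ell/24$.
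\end{proof}

Conjugate gradients stores a constant number of vectors and needs $O(\ell)$ passes. In the range covered by the corollary, raising the memory to $cm^2/\ell^4$ bits, and using the entries of the matrix in any way at all, improves this by at most a constant factor.

\end{document}
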